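\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\sig}{\operatorname{sig}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\lef}{\mathsf{L}}
\newcommand{\rig}{\mathsf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}

\title{\bf On Exchanging Bases in Regular Matroids\\ (with Connections to Toric Ideals and Markov Bases)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any two sequences of bases of a regular matroid with the same multiset union are connected by symmetric exchanges. This settles White's 1980 conjecture for regular matroids. It extends Blasiak's theorem on graphic matroids, and the theorem of B\'erczi, M\'atrav\"olgyi and Schwarcz on sequences of length two. It follows that the toric ideal of a regular matroid is generated by quadrics. We obtain the last conclusion for max-flow min-cut matroids as well.
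\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that a multiset of elements of a matroid has been partitioned into bases in two ways. Can one partition be turned into the other by changing only two bases at a time? This question appears in three areas: it is an exchange problem for matroids, a question about the equations of a toric variety, and a question about the connectivity of a Markov chain.

\paragraph{Bases in matroids}
A \emph{symmetric exchange} replaces two bases $B$ and $B'$ by $B-e+f$ and $B'-f+e$, where $e\in B\setminus B'$, $f\in B'\setminus B$, and both new sets are bases. Two sequences of bases of equal length are \emph{compatible} if every element occurs equally often in both. Symmetric exchanges preserve compatibility. White~\cite{Whi80} conjectured that any two compatible sequences are connected by them.

Blasiak~\cite{Bla08} proved the conjecture for graphic matroids, building on the case of two spanning trees~\cite{FRS85}. The cographic case follows by taking complements. McGuinness~\cite{McG20} extended Blasiak's theorem to a class of frame matroids that includes the signed-graphic ones. Forms of the conjecture are also known for matroids of rank three~\cite{Kas10}, sparse paving matroids~\cite{Bon13} and strongly base orderable matroids~\cite{LM14}. We make no claim about arbitrary matroids, for which we recall that Larson has announced a counterexample to the symmetric-exchange form.

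Regular matroids, those represented by totally unimodular matrices, are the classical common generalization of graphic and cographic matroids. B\'erczi, M\'atrav\"olgyi and Schwarcz~\cite{BMS24} proved the conjecture for sequences of \emph{two} bases of a regular matroid. Theirs is the closest earlier result. To our knowledge, the regular case was open for every length greater than two.

\paragraph{Toric ideals}
Let $\mathbb K$ be a field. The toric ideal $I_M$ of a matroid $M$ is the kernel of the map
\[
\mathbb K[y_B : B\text{ a base of }M]\to\mathbb K[x_e: e\in E(M)],\qquad y_B\mapsto\prod_{e\in B}x_e .
\]
The algebraic form of White's conjecture says that $I_M$ is generated by quadrics. Laso\'n and Micha{\l}ek~\cite{LM14} proved this up to saturation for all matroids. A result on pairs of bases describes the quadrics in $I_M$, but does not show that they generate it.

\paragraph{Markov bases}
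To sample a partition into bases, one would like to run a random walk with local steps. A set of moves that connects all partitions of every multiset is called a Markov basis. Diaconis and Sturmfels~\cite{DS98} showed that Markov bases correspond to binomial generating sets of the toric ideal. So quadratic generation says that steps involving two bases suffice.

\subsection{Our results}

\paragraph{Changing two bases at a time}
A \emph{$2$-move} replaces two bases in a multiset of bases by two bases with the same multiset union. Call a matroid \emph{quadratic} if any two compatible multisets of its bases are connected by $2$-moves.

\begin{theorem}[\textbf{Two bases at a time suffice}]\label{thm:main}
Every regular matroid is quadratic.
\end{theorem}

\paragraph{Symmetric exchanges}
Combined with the theorem on pairs from~\cite{BMS24}, this gives the strongest, ordered, form of the conjecture.

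\begin{theorem}[\textbf{White's conjecture for regular matroids}]\label{thm:white}
For every $k$, any two compatible sequences of $k$ bases of a regular matroid are connected by symmetric exchanges.
\end{theorem}

\paragraph{Generators of toric ideals}
The algebraic consequence holds for a somewhat larger class, which contains the max-flow min-cut matroids. Here $F_7$ is the Fano matroid.

\begin{corollary}[\textbf{Quadratic generation}]\label{cor:toric}
Let $M$ be a binary matroid that has no $F_7$-minor or has no $F_7^*$-minor. Then $I_M$ is generated by quadrics. If $M$ is regular, then $I_M$ is generated by the binomials of symmetric exchanges.
\end{corollary}

\subsection{Techniques}

Seymour's theorem~\cite{Sey80} builds regular matroids from graphic matroids, cographic matroids and $R_{10}$ by $1$-, $2$- and $3$-sums. All three kinds of building block are known to be quadratic, and so are $1$- and $2$-sums of quadratic matroids (see Shibata~\cite{Shi16}). The difficulty is the $3$-sum.

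Our use of Seymour's theorem resembles the work of Gurjar and Vishnoi~\cite{GV21} on near-minimum circuits. They project a circuit onto the parts of a Seymour decomposition and record in a \emph{signature} how the projections meet the gluing sets. They then treat one signature class at a time, with most projections held fixed, using a form of the decomposition chosen for that class. We borrow the term signature for the projections of bases. We freeze the projections on one side of a $3$-sum and keep only their signatures, which we model by a triangle or by a star according to the collection.

Other ingredients have precedents too. The description of the bases of a $3$-sum is standard, and is also used in~\cite{BMS24}. Lifting moves from the two sides and gluing them is the theme of toric fiber products~\cite{Sul07,EKS14}. Three steps are particular to our problem: removing a cubic relation (Lemma~\ref{lem:rematch}), restoring the frozen side exactly (Lemma~\ref{lem:freeze}), and making the two sides move together when neither can move alone (Section~\ref{sec:levels}).

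\subsection{Future directions}

Our induction gives no polynomial bound on the number of exchanges. Such a bound is known for pairs~\cite{BMS24}, and it would be interesting to have one for all lengths. Apart from the induction hypothesis, our treatment of $3$-sums uses regularity only in Lemma~\ref{lem:merge}(b). Can that use be avoided? This would reduce quadratic generation for binary matroids to the internally $4$-connected case.

\subsection{Organization of the rest of the paper}

Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:prelim} states the results we cite and introduces signatures. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Theorem~\ref{thm:white} and Corollary~\ref{cor:toric} are derived in Section~\ref{sec:consequences}.

\section{Overview of our proof}\label{sec:overview}

We use induction on the number of elements. In the main case, the ground set has a left side and a right side whose spans meet in a line with three points $s_1,s_2,s_3$. A base projects to a \emph{piece} on each side. The signature of a piece says which of the three points it spans: none, exactly one, or all. Two pieces form a base precisely when their signatures are complementary. The proof has four steps.

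\begin{itemize}
\item \textbf{Rematching the pieces} (Section~\ref{sec:rematch}). The same left and right pieces can often be matched into bases in several ways. Two such matchings differ by swaps and by rotations of three bases. We perform a rotation with four $2$-moves.

\item \textbf{Freezing one side} (Section~\ref{sec:freeze}). We replace the right side by three elements and apply induction. The resulting moves can be imitated in the original matroid, so that the right pieces end as they began. Thus either side can be changed at will, as long as the signatures still match.

\item \textbf{Classifying by levels} (Section~\ref{sec:classify}). We sort the collections by the number of pieces that span $s_1$. Each level lies in one equivalence class, and no level is skipped.

\item \textbf{Joining consecutive levels} (Section~\ref{sec:levels}). Usually one side can pass to the next level while the other stays frozen. If this fails, then one signature is missing from the relevant collections. We use its absence to bring the changes on both sides into the same two bases.
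\end{itemize}

\section{Matroid preliminaries}\label{sec:prelim}

We follow the terminology of Oxley~\cite{Oxl11}. The elements of a binary matroid are treated as vectors over $GF(2)$, and $\spn{P}$ is the span of $P$. Taking complements of bases shows that the dual of a quadratic matroid is quadratic.

\begin{fact}[\textbf{The building blocks}~\cite{Bla08,McG20}]\label{fac:blocks}
Graphic matroids and signed-graphic matroids are quadratic. Hence so are cographic matroids and $R_{10}$.
\end{fact}

\noindent
Here we use that $R_{10}$ is the signed-graphic matroid of $K_5$ with all edges negative. Its circuits are the $4$-cycles and the pairs of triangles that share exactly one vertex.

\begin{fact}[\textbf{Augmenting paths}~\cite{Edm65}]\label{fac:augment}
Let $I$ and $J$ be independent sets of vectors and let $s\neq0$ be a vector. At least one of the following holds.
\begin{enumerate}
\item The multiset $I+J+s$ has a partition into independent sets $I',J'$ with $\spn{I}\subseteq\spn{I'}$ and $\spn{J}\subseteq\spn{J'}$.
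\item Some subspace $W\ni s$ is spanned by $I\cap W$ and also by $J\cap W$.
\end{enumerate}
\end{fact}

\noindent
This is one step of the matroid partition algorithm. Along a shortest augmenting path, every entering vector but the last lies in the span of the set that it enters, so the spans only grow. If there is no augmenting path, then $W$ is the span of the vectors reachable from $s$.

\subsection*{Separations and signatures}

Let $M$ be a binary matroid, and partition its ground set into two \emph{sides} $E_\lef$ and $E_\rig$. Put $V_\lef=\spn{E_\lef}$, $V_\rig=\spn{E_\rig}$ and $\Lambda=V_\lef\cap V_\rig$. For $*\in\{\lef,\rig\}$, a \emph{piece} of side $*$ is an independent set $P\subseteq E_*$ with $\spn{P}+\Lambda=V_*$. Its \emph{signature} is the subspace $\sig P=\spn{P}\cap\Lambda$. Note that
\begin{equation}\label{eq:size}
|P|=\dim V_*-\dim\Lambda+\dim\sig P .
\end{equation}

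\begin{observation}[Projections of a base]\label{obs:bases}
For $P\subseteq E_\lef$ and $Q\subseteq E_\rig$, the set $P\cup Q$ is a base if and only if $P$ and $Q$ are pieces and $\Lambda=\sig P\oplus\sig Q$.
\end{observation}

\begin{proof}
If $P\cup Q$ is a base, then $\spn{P}+V_\rig\supseteq V_\lef$, and so $\spn{P}+\Lambda=V_\lef$. Thus $P$ is a piece, and likewise $Q$. For pieces, we have $\spn{P}\cap\spn{Q}=\sig P\cap\sig Q$. By~\eqref{eq:size}, the union has the size of a base exactly when the dimensions of the signatures add up to $\dim\Lambda$.
\end{proof}

\noindent
We write such a base as $(P,Q)$. A \emph{repartition} of two pieces of one side is a pair of pieces with the same multiset union. By~\eqref{eq:size}, it preserves the sum of the dimensions of the two signatures. A \emph{swap} exchanges the right pieces of two bases, provided that the results are bases. A swap is a $2$-move.

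\begin{lemma}[Small separations; cf.~\cite{Shi16}]\label{lem:small}
If a binary matroid $M$ is not $3$-connected and all its proper minors are quadratic, then $M$ is quadratic.
\end{lemma}

\begin{proof}
Choose nonempty sides with $\Lambda=0$, or sides of size at least two with $\Lambda=\spn{s}$. Let $N_*$ be the matroid on $E_*$, together with a new element $s$ in the second case. It is isomorphic to a proper minor of $M$.

Take two compatible multisets of bases. Replacing each right piece by $\emptyset$ or $\{s\}$, according to its signature, gives compatible multisets of bases of $N_\lef$. Connect these by $2$-moves. Each move repartitions two left pieces and keeps their unordered pair of signatures. So it can be performed in $M$ with the same right pieces. In this way we make the left pieces agree, and then in the same way the right pieces. Swaps finish the proof.
\end{proof}

\subsection*{$3$-sums and Seymour's theorem}

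Now suppose that $\Lambda=\{0,s_1,s_2,s_3\}$. A piece is \emph{null} if its signature is $0$, and \emph{full} if its signature is $\Lambda$. Null and full pieces are \emph{extreme}. Any other piece is a \emph{middle} piece, and we say that it has \emph{signature $i$} if it spans $s_i$. So a base consists of a full and a null piece, or of two middle pieces with different signatures.

Let $M_*^\Delta$ be the matroid on $E_*$ and three new elements $s_1,s_2,s_3$, the \emph{triangle}. Let $M_*^Y$ be the matroid on $E_*$ and three new elements $o+s_1,o+s_2,o+s_3$, the \emph{star}, where $o$ is a new independent vector. In both matroids, the spans of $E_*$ and of the new elements meet in $\Lambda$. Thus Observation~\ref{obs:bases} applies to them.

\begin{fact}[\textbf{Seymour's theorem}~\cite{Sey80}; see~\cite{Oxl11}]\label{fac:seymour}
Let $M$ be a $3$-connected regular matroid that is not graphic, cographic or isomorphic to $R_{10}$. Then $M$ has sides with $|E_\lef|,|E_\rig|\ge4$ and $\dim\Lambda=2$. For such sides, $M^\Delta_\lef$ and $M^\Delta_\rig$ are isomorphic to minors of $M$.
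\end{fact}

\noindent
The matroid $M_*^Y$ arises from $M_*^\Delta$ by a $\Delta$--$Y$ exchange, which preserves regularity (see~\cite[Chapter~11]{Oxl11}). So all four matroids $M_*^\Delta,M_*^Y$ are regular and have fewer elements than $M$.

\section{Connecting collections of bases in a regular matroid}\label{sec:main}

We prove Theorem~\ref{thm:main} by induction on the number of elements. By Fact~\ref{fac:blocks} and Lemma~\ref{lem:small}, we may assume that $M$ has sides as in Fact~\ref{fac:seymour}. By induction, the four matroids $M_*^\Delta,M_*^Y$ are quadratic. Every lemma below remains true if the sides are exchanged or the indices $1,2,3$ are permuted.

Fix a multiset $U$ that is a union of $k$ bases. A \emph{decomposition} is a multiset of $k$ bases with union $U$. Two decompositions are \emph{equivalent} if they are connected by $2$-moves. We must show that there is only one equivalence class.

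A \emph{state} of a side is a multiset of $k$ pieces whose union is the part of $U$ in that side. Every decomposition has a left state and a right state. By~\eqref{eq:size}, the number of full pieces minus the number of null pieces is the same in all states of a side. It has opposite values on the two sides. Let $d$ be its absolute value, and put $t=k-d$.

For a state $\cX$, let $z(\cX)$ be the smaller of its numbers of full and null pieces. Then $\cX$ has $t-2z(\cX)$ middle pieces. We call $\cX$ \emph{normal} if $z(\cX)=0$. The \emph{profile} of a normal state is $(m_1,m_2,m_3)$, where $m_i$ counts its pieces of signature $i$. By Hall's theorem, normal left and right states with profiles $m$ and $n$ can be matched into a decomposition if and only if
\begin{equation}\label{eq:hall}
m_i+n_i\le t\qquad\text{for } i=1,2,3 .
\end{equation}
In that case we say that they \emph{fit}.

\subsection{Rematching the pieces}\label{sec:rematch}

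A \emph{mixed pair} consists of two middle pieces of one side with different signatures. Any left mixed pair and any right mixed pair can be matched into two bases. If a piece $P$ spans $s_i$, let $C_i(P)$ be the unique subset of $P$ with sum $s_i$. For $g\in C_i(P)$ we have $\spn{P-g}+\spn{s_i}=\spn{P}$. Hence $P-g$ is a piece that does not span $s_i$.

\begin{lemma}[Merging and splitting]\label{lem:merge}\leavevmode
\begin{enumerate}
\item[(a)] Let $P,Q$ be a mixed pair, where $P$ has signature $i$. Then some $g\in C_i(P)$ lies outside $\spn{Q}$. For any such $g$, the piece $P-g$ is null and $Q+g$ is full.
\item[(b)] A full piece and a null piece can be repartitioned into a mixed pair.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The element $g$ exists because $s_i\notin\spn{Q}$. The signatures follow from~\eqref{eq:size}.

(b) Let $P$ be full and $Q$ null. Represent the regular matroid $M_*^\Delta$ over the reals, and let $\Pi$ be the plane spanned by the triangle. Then $P$ is a basis of the whole space, and the span of $Q$ is a complement of $\Pi$. For $g\in P$, let $u_g$ be the coordinate functional of $g$ in the basis $P$. Let $v_g$ be the projection of $g$ to $\Pi$ along the span of $Q$. Then
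\[
x=\sum_{g\in P}u_g(x)\,v_g\qquad\text{for all }x\in\Pi .
\]
Taking traces gives $\sum_g u_g(v_g)=2$. Choose $g$ with $u_g(v_g)\ne0$.

Since $u_g$ does not vanish on $\Pi$, the set $P-g$ is spanning together with the triangle. Since $v_g\neq0$, the set $Q+g$ is independent. So both are pieces, and by~\eqref{eq:size} both are middle pieces. Their real spans meet $\Pi$ in the lines $\Pi\cap\ker u_g$ and $\mathbb Rv_g$. These lines differ, so the two pieces span different elements of the triangle.
\end{proof}

\noindent
We call the repartition in (a) a \emph{merge}, and a repartition as in (b) a \emph{split}. A \emph{normalization} of a state $\cX$ is a normal state obtained by splitting $z(\cX)$ disjoint pairs. A base of the form (full, null) and a base of the form (null, full) can be split on both sides in one $2$-move. Therefore:

\begin{observation}\label{obs:normal}
Every decomposition is equivalent to one whose states are normalizations of its own states.
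\end{observation}

\begin{lemma}[Rematching]\label{lem:rematch}
Two decompositions with the same normal left state and the same normal right state are equivalent.
\end{lemma}

\begin{proof}
For $i\ne j$, let $x_{ij}$ be the number of bases with left signature $i$ and right signature $j$. Swaps let us permute the pieces of any one signature on either side. So two of our decompositions with the same $x$ are equivalent.

In general, the two arrays $x$ have the same row and column sums. Their difference is therefore an integer multiple of the array with $+1$ at $12,23,31$ and $-1$ at $13,21,32$. So it suffices to connect
\[
(P_1,Q_3),\ (P_2,Q_1),\ (P_3,Q_2)\qquad\text{to}\qquad (P_1,Q_2),\ (P_2,Q_3),\ (P_3,Q_1),
\]
where $P_i$ and $Q_i$ have signature $i$.

Choose $g\in C_1(P_1)\setminus\spn{P_2}$ and $h\in C_2(P_2)\setminus\spn{P_3}$. By Lemma~\ref{lem:merge}(a), the pieces $P_1-g$ and $P_2-h$ are null, and $P_2+g$ and $P_3+h$ are full. As $h\in C_2(P_2+g)$, the piece $P_2+g-h$ is a middle piece whose signature is not $2$. Merge $Q_1,Q_3$ into a full piece $F$ and a null piece $Z$. Each row of the following table consists of three bases, and consecutive rows differ by a $2$-move.
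\[
\begin{array}{lll}
(P_1,\,Q_3) & (P_2,\,Q_1) & (P_3,\,Q_2)\\
(P_1-g,\,F) & (P_2+g,\,Z) & (P_3,\,Q_2)\\
(P_1-g,\,F) & (P_3+h,\,Z) & (P_2+g-h,\,Q_2)\\
(P_2-h,\,F) & (P_3+h,\,Z) & (P_1,\,Q_2)\\
(P_2,\,Q_3) & (P_3,\,Q_1) & (P_1,\,Q_2)
\end{array}
\]
The first and last rows are the two triples that we had to connect.
\end{proof}

\subsection{Freezing one side}\label{sec:freeze}

We model the right side by the triangle if its normal states have no full piece, and by the star otherwise. Let $N$ be $M_\lef^\Delta$ or $M_\lef^Y$ accordingly.

The \emph{tokens} of a piece of the triangle are the indices of the elements it contains. The tokens of a piece of the star are the indices of the elements it omits. In both cases, the pieces correspond to the token sets of size at most two. The piece with the single token $i$ has signature $i$. The piece with no token is extreme, of the kind that occurs in the normal right states. The pieces with two tokens are extreme of the opposite kind.

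\begin{lemma}[Connectivity of one side]\label{lem:side}
Any two states of a side are connected by repartitions of pairs.
\end{lemma}

\begin{proof}
Consider the left side. After splitting, we may assume that both states are normal, with profiles $m$ and $m'$. Since $\sum_i(t-\max\{m_i,m_i'\})\ge t$, there are integers $0\le n_i\le t-\max\{m_i,m'_i\}$ with sum $t$. Take $n_i$ pieces of the model with the single token $i$, and $d$ pieces with no token. By~\eqref{eq:hall}, these complete both states to multisets of bases of $N$, and the two multisets are compatible. Connect them by $2$-moves and discard the pieces of the model.
\end{proof}

\begin{lemma}[Freezing]\label{lem:freeze}
Two decompositions with the same normal right state are equivalent.
\end{lemma}

\begin{proof}
Let $\cQ$ be the common right state. Call a decomposition \emph{$\cQ$-based} if its right state arises from $\cQ$ by merging some disjoint mixed pairs.

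\begin{claim}\label{cla:based}
Two $\cQ$-based decompositions with the same left state $\cX$ are equivalent.
\end{claim}

\begin{proof}
Fix a normalization $\cX^\circ$ of $\cX$, and the $z(\cX)$ pairs that are split to obtain it. In either decomposition, exactly $z(\cX)$ pairs of $\cQ$ have been merged. Use swaps to place each merged right pair in the same two bases as one of the fixed left pairs. In each such pair of bases, split the left pieces and undo the merge on the right. This is a $2$-move, since two mixed pairs can always be matched. We reach a decomposition with states $\cX^\circ$ and $\cQ$, and Lemma~\ref{lem:rematch} applies.
\end{proof}

In the two given decompositions, replace each piece of $\cQ$ by the piece of the model that has the same signature and at most one token. We obtain compatible multisets of bases of $N$. Connect them by $2$-moves.

Each multiset $\cD$ on the way can be \emph{lifted} to a $\cQ$-based decomposition with the same left state, as follows. Assign the pieces of $\cQ$ of signature $i$ bijectively to the occurrences of the token $i$.
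\begin{itemize}
\item A base with one token receives the assigned piece.
\item For a base with two tokens, merge the two assigned pieces. The base receives the resulting piece of the kind that it needs, and the other piece is left over.
\item The bases with no token receive the leftover pieces and the $d$ extreme pieces of $\cQ$, in any order.
\end{itemize}
The numbers agree in the last step, because there are $t=k-d$ tokens in total.

Let $\cD$ and $\cD'$ be consecutive multisets. By Claim~\ref{cla:based}, it suffices to find $\cQ$-based decompositions that have the left states of $\cD$ and $\cD'$ and differ by a $2$-move. Consider the two bases that change, and the unordered pair of signatures of their pieces in the model.

\emph{Case 1: this pair is the same in $\cD$ and $\cD'$.} Lift $\cD$, repartition the two left pieces as in the move, and attach the same two right pieces.

The pair of signatures cannot change if the two bases hold zero, one or four tokens in total. Nor can it change if they hold two or three tokens with a repetition. This leaves two cases.

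\emph{Case 2: the token sets are $\{i\},\{j\}$ in one multiset and $\{i,j\},\emptyset$ in the other.} Lift the second multiset so that the base with no token receives the piece left over from the base with tokens $\{i,j\}$. Undoing that merge, while repartitioning the left pieces as in the move, is the required $2$-move.

\emph{Case 3: the two bases hold the tokens $1,2,3$.} Exactly one of the two left pieces is a middle piece. Let its signature be $j$ in $\cD$ and $j'$ in $\cD'$, and choose an index $i\notin\{j,j'\}$. In both multisets, give the token $i$ to the base with this middle piece, and the other two tokens to the other base. We again have multisets of bases of $N$, with unchanged left states. Now Case~1 applies.
\end{proof}

\subsection{Classifying the states by levels}\label{sec:classify}

For a state $\cX$, define its \emph{levels}
\[
a_i(\cX)=z(\cX)+\#\{\text{pieces of $\cX$ of signature } i\},\qquad i=1,2,3.
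\]
This is the number of pieces that span $s_i$, minus a constant ($d$ or $0$) that depends only on the side. A split into signatures $i$ and $j$ keeps $a_i$ and $a_j$, and lowers the third level by one. Counting the middle pieces gives
\begin{equation}\label{eq:levels}
a_1(\cX)+a_2(\cX)+\#\{\text{pieces of $\cX$ of signature }3\}=t .
\end{equation}

Say that a left state $\cX$ and a right state $\cY$ are \emph{linked} if every normalization of $\cX$ fits every normalization of $\cY$. Suppose that they are linked. By Lemma~\ref{lem:freeze}, applied to both sides, all decompositions that use a normalization of $\cX$ or of $\cY$ lie in one equivalence class. We denote this class by both $[\cX]$ and $[\cY]$. By Observation~\ref{obs:normal}, it also contains every decomposition that uses $\cX$ or $\cY$.

\begin{lemma}[Linked states]\label{lem:linked}
A left state $\cX$ and a right state $\cY$ are linked in each of the following cases.
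\begin{enumerate}
\item[(a)] $a_1(\cX)+a_1(\cY)=t$.
\item[(b)] $a_1(\cX)+a_1(\cY)=t-1$, and signatures $2$ and $3$ both occur among the pieces of $\cX$ and $\cY$ taken together.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varepsilon=0$ in (a) and $\varepsilon=1$ in (b). Normalize both states, and suppose that $w$ of the splits produce signatures $2$ and $3$. Let $\sigma$ be the sum of the two profiles. Then
\[
\sigma_1=t-\varepsilon-w,\qquad \sigma_2\ge w+\varepsilon,\qquad \sigma_3\ge w+\varepsilon .
\]
Since $\sigma_1+\sigma_2+\sigma_3=2t$, each $\sigma_i$ is at most $t$. This is~\eqref{eq:hall}.
\end{proof}

A pair of pieces of one side is \emph{free for $i$} if it has a repartition in which fewer pieces span $s_i$. We write \emph{free} for ``free for $1$''.

\begin{lemma}[Free pairs]\label{lem:free}
Let $P,Q$ be pieces of one side, exactly $a$ of which span $s_1$. The following are equivalent.
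\begin{enumerate}
\item[(i)] The pair is free.
\item[(ii)] Every subspace $W\ni s_1$ satisfies $|P\cap W|+|Q\cap W|<2\dim W-2+a$.
\item[(iii)] The pair has a repartition in which exactly $a-1$ pieces span $s_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A piece has at most $\dim W$ elements in $W$, and at most $\dim W-1$ if it does not span $s_1$. Applying this to a repartition shows that (i) implies (ii). Clearly (iii) implies (i).

Assume (ii). Add an auxiliary copy of $s_1$ to each of $P,Q$ that does not span $s_1$. Call the resulting independent sets $I,J$, and apply Fact~\ref{fac:augment} with $s$ a further auxiliary copy of $s_1$. Its second outcome would give $|P\cap W|+|Q\cap W|=2\dim W-(2-a)$, contrary to (ii).

So we obtain independent sets $I',J'$ that both span $s_1$. Exactly $3-a$ of them contain an auxiliary copy. Delete these copies. The remaining sets are pieces, because $\spn{I'}\supseteq\spn{P}$ and $\spn{J'}\supseteq\spn{Q}$. The ones that span $s_1$ are those that had no auxiliary copy, and there are $a-1$ of these.
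\end{proof}

\noindent
Condition (ii) has the following immediate consequence.

\begin{observation}\label{obs:free}
A free pair $P,Q$ stays free if $Q$ is replaced by a piece $Q+g$ and this raises $a$ by one. It also stays free if $Q$ is replaced by a piece $Q-g$ and this leaves $a$ unchanged.
\end{observation}

\begin{lemma}[No level is skipped]\label{lem:skip}
Suppose that a side has a state with $a_1\ge\ell$ and a state with $a_1<\ell$. Then it has a state with $a_1=\ell$ that contains a free pair. In particular, it has a state with $a_1=\ell-1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:side}, some repartition of a pair takes a state with $a_1\ge\ell$ to a state with $a_1<\ell$. The first state has $a_1\in\{\ell,\ell+1\}$. If $a_1=\ell+1$, use Lemma~\ref{lem:free}(iii) to lower it by exactly one. The new pair is still free, as it has the same repartitions. The last assertion also follows from Lemma~\ref{lem:free}(iii).
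\end{proof}

\subsection{Joining consecutive levels}\label{sec:levels}

To change both sides in a single $2$-move, we need free pairs whose signatures match. The next lemma supplies them.

\begin{lemma}[Choosing the free pair]\label{lem:choose}
Let $\ell\ge2$. Suppose that a side has a state with $a_1=\ell$ that contains a free pair. Suppose also that
\begin{equation}\label{eq:no3}
\text{no state of this side with $a_1=\ell-1$ has a piece of signature $3$.}
\end{equation}
Then the side has a normal state with profile $(\ell,t-\ell,0)$ in which two pieces of signature $1$ can be repartitioned into a full and a null piece.
\end{lemma}

\begin{proof}
We modify the given state, keeping $a_1=\ell$ and keeping a distinguished free pair $P,Q$. At every stage, no piece outside this pair has signature $3$. Otherwise Lemma~\ref{lem:free}(iii) would give a state that contradicts~\eqref{eq:no3}.

\emph{Step 1: we give $P$ signature $1$.} Suppose that neither piece has signature $1$. One of them spans $s_1$, and so is full. If the other were not null, every repartition would have the same number of full pieces, and the pair would not be free. So the other piece is null. Split the pair. By~\eqref{eq:no3}, the new signatures are not $2$ and $3$. Thus one of them is $1$, the level $a_1$ is unchanged, and the pair is still free.

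\emph{Step 2: we make $Q$ span $s_1$.} Suppose that it does not. As $\ell\ge2$, some piece $Z$ outside the pair spans $s_1$. Choose a linear functional $\phi$ that vanishes on $Q$ and has $\phi(s_1)=1$. If $Q$ is null, require also that $\phi(s_2)=0$. Some $g\in C_1(Z)$ has $\phi(g)=1$. Move $g$ from $Z$ to $Q$.

The piece $Z-g$ does not span $s_1$. If $Q$ is a middle piece, then $Q+g$ is full. If $Q$ is null, then $Q+g$ spans a vector of $\Lambda$ on which $\phi$ equals $1$, so it has signature $1$ or $3$. Signature $3$ would give a state with $a_1=\ell-1$, contrary to~\eqref{eq:no3}. Hence $Q+g$ spans $s_1$, and $a_1$ is unchanged. The pair $P,Q+g$ is free by Observation~\ref{obs:free}.

\emph{Step 3: we give $Q$ signature $1$.} Suppose that $Q$ is full. At least $a_1=\ell\ge2$ pieces are null or have signature $1$. So some such piece $Z$ lies outside the pair. Choose a linear functional $\psi$ that vanishes on $Z$ and on $s_1$, and has $\psi(s_2)=1$. Some $g\in C_2(Q)$ has $\psi(g)=1$. Move $g$ from $Q$ to $Z$.

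If $Z$ has signature $1$, then $Z+g$ is full. If $Z$ is null, then $Z+g$ has signature $2$ or $3$. In both cases $Z+g$ spans $s_1$ exactly when $Z$ does. The piece $Q-g$ has signature $1$ or $3$, and signature $3$ would again contradict~\eqref{eq:no3}. So $Q-g$ has signature $1$, and $a_1$ is unchanged. The pair $P,Q-g$ is free by Observation~\ref{obs:free}.

\emph{Step 4: we normalize.} Both $P$ and $Q$ now have signature $1$. Split pairs of a full and a null piece, one at a time. A split into signatures $2,3$ would contradict~\eqref{eq:no3}. A split into signatures $1,3$ would keep $a_1=\ell$ and create signature $3$ outside the free pair, which is also impossible. So every split has signatures $1,2$, and we reach a normal state with profile $(\ell,t-\ell,0)$.

Finally, Lemma~\ref{lem:free}(iii) repartitions $P,Q$ so that exactly one piece spans $s_1$. The result is a full and a null piece, or a mixed pair. In the second case, merge it.
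\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Observation~\ref{obs:normal}, it suffices to connect two decompositions with normal states. Let their left and right profiles be $m,n$ and $m',n'$. If the left state of the first fits the right state of the second, then two applications of Lemma~\ref{lem:freeze} suffice. Otherwise, after permuting the indices, $m_1+n_1'>t$. Hence
\[
m_1'\le t-n_1'<m_1\qquad\text{and}\qquad n_1\le t-m_1<n_1' .
\]
By Lemma~\ref{lem:skip}, for each integer $p$ with $t-n_1'\le p\le m_1$, there are left states with $a_1=p$ and right states with $a_1=t-p$. Any such left state is linked to any such right state, by Lemma~\ref{lem:linked}(a). So they all determine the same class, which we call $K_p$. Our two decompositions lie in $K_{m_1}$ and $K_{t-n_1'}$.

It remains to show that $K_p=K_{p-1}$ whenever $t-n_1'<p\le m_1$. Put $q=t+1-p$, so that $p,q\ge1$. The values of $a_1$ are as follows.
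\[
\begin{array}{c|cc}
 & \text{left} & \text{right}\\ \hline
K_p & p & q-1\\
K_{p-1} & p-1 & q
\end{array}
\]
By Lemma~\ref{lem:skip}, some left state with $a_1=p$ contains a free pair, and so does some right state with $a_1=q$.

\medskip\noindent
\emph{The case $t=1$.} Here $p=q=1$, and every state is normal with exactly one middle piece. On each side, the free pair consists of a piece of signature $1$ and an extreme piece. It can be repartitioned into a middle piece of another signature and an extreme piece of the same kind. Match the left pair before its repartition with the right pair after its repartition, and match the remaining extreme pieces arbitrarily. This decomposition lies in $K_1$. Performing the left repartition and undoing the right one is a $2$-move into $K_0$.

\medskip\noindent
\emph{The case $t\ge2$.} The table is symmetric in the two sides, and $p+q\ge3$. So we may assume that $q\ge2$. Suppose for a contradiction that $K_p\ne K_{p-1}$. Lemma~\ref{lem:linked}(b) then gives:
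\begin{quote}
$(\ast)$ A left state with $a_1=p-1$ and a right state with $a_1=q-1$ never contain, between them, both signatures $2$ and $3$.
\end{quote}

We first find a left state $\cX$ with $a_1=p-1$ that has a piece of signature $2$ or $3$. Any left state with $a_1=p-1$ has $q-z$ such pieces, where $z$ is its value of $z(\cdot)$. Take a left state $\cX^+$ with $a_1=p$ and a free pair. Repartition this pair to get a state $\cX^-$ with $a_1=p-1$. If $z(\cX^-)<q$, take $\cX=\cX^-$.

Otherwise $z(\cX^-)\ge2$. A repartition of a free pair is never two full pieces or two null pieces. So there are a full piece and a null piece outside the repartitioned pair, and these belong to both $\cX^+$ and $\cX^-$. Choose a split of them. If it has signatures $2$ and $3$, apply it to $\cX^+$. If not, apply it to $\cX^-$. Either way we obtain the desired state $\cX$.

After exchanging the indices $2$ and $3$ if necessary, $\cX$ has a piece of signature $2$. By $(\ast)$, neither $\cX$ nor any right state with $a_1=q-1$ has a piece of signature $3$. Thus Lemma~\ref{lem:choose} applies to the right side with $\ell=q$. It gives a normal right state $\cY^*$ with profile $(q,t-q,0)$ and a distinguished pair of pieces of signature $1$. Note that $[\cY^*]=K_{p-1}$.

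Next we apply Lemma~\ref{lem:choose} to the left side, with the indices $1$ and $2$ exchanged. We check its two hypotheses. By~\eqref{eq:levels}, we have $a_2(\cX)=q$ and $a_2(\cX^+)\le q-1$. So by Lemma~\ref{lem:skip}, some left state with $a_2=q$ contains a pair that is free for $2$.

For the second hypothesis, let $\cX'$ be any left state with $a_2=q-1$. Take a right state $\cY$ with $a_1=q-1$. It has no piece of signature $3$, so $a_2(\cY)=t-q+1$ by~\eqref{eq:levels}. Lemma~\ref{lem:linked}(a), for the index $2$, gives $[\cX']=[\cY]=K_p$. On the other hand,
\[
a_2(\cX')+a_2(\cY^*)=t-1,
\]
and $\cY^*$ has a piece of signature $1$. If $\cX'$ had a piece of signature $3$, then Lemma~\ref{lem:linked}(b), for the index $2$, would give $[\cX']=[\cY^*]=K_{p-1}$. Hence $\cX'$ has no such piece.

We therefore obtain a normal left state $\cX^*$ with profile $(t-q,q,0)$ and a distinguished pair of pieces of signature $2$. Match $\cX^*$ with $\cY^*$ so that the two distinguished pairs lie in the same two bases. This decomposition belongs to $K_{p-1}$. Now repartition each distinguished pair into a full and a null piece, and match full with null. This is a single $2$-move. The new right state has $a_1=q-1$, so the new decomposition belongs to $K_p$. This contradicts $K_p\neq K_{p-1}$ and completes the proof.
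\end{proof}

\section{Symmetric exchanges and toric ideals}\label{sec:consequences}

We need the following result on pairs.

\begin{fact}[\textbf{Pairs of bases}~\cite{BMS24}]\label{fac:pairs}
Any two compatible ordered pairs of bases of a regular matroid are connected by symmetric exchanges.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:white}]
By Theorem~\ref{thm:main}, a sequence of $2$-moves turns the first sequence of bases into a permutation of the second. Transpositions then correct the order. Each $2$-move and each transposition replaces an ordered pair of bases by a compatible ordered pair. By Fact~\ref{fac:pairs}, it can be carried out by symmetric exchanges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
The ideal $I_M$ is spanned by the binomials
\[
y_{B_1}\cdots y_{B_k}-y_{B'_1}\cdots y_{B'_k}
\]
of compatible multisets of bases. If two multisets differ by a $2$-move, their binomial is a monomial times a quadratic binomial of $I_M$. Summing along a sequence of moves shows that $I_M$ is generated by quadrics whenever $M$ is quadratic. For regular $M$, the same argument with Theorem~\ref{thm:white} gives the statement on symmetric exchanges.

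It remains to show that a binary matroid with no $F_7^*$-minor is quadratic, since the other case is dual. This class is minor-closed. By Lemma~\ref{lem:small} and induction, we may assume that $M$ is $3$-connected. Then $M$ is regular or isomorphic to $F_7$, by Seymour~\cite[(7.6)]{Sey80}. The first case is Theorem~\ref{thm:main}. In the second case $M$ has rank three, and every matroid of rank three is quadratic by Kashiwabara's theorem~\cite{Kas10}.
\end{proof}

\end{document}
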